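\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\Z}{{\rm Z}}
\newcommand{\T}{{\rm T}}
\newcommand{\tn}{{\rm tn}}
\newcommand{\lip}{{\rm lip}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{{\rm d}}
\newcommand{\Cat}[1]{{\rm CAT}(#1)}
\newcommand{\fr}{\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

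\title[Convex hulls and Rademacher's theorem in $\Cat\kappa$-spaces]{Non-compact convex hulls and Rademacher's theorem in $\Cat\kappa$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a complete two-dimensional $\Cat0$ space containing three points whose closed convex hull is not compact. This gives a negative answer to a question of Gromov. In fact, every bounded separable $\Cat0$ space, for instance the unit ball of $\ell^2$, embeds isometrically in the closed convex hull of three points of some complete $\Cat0$ space.

At infinitesimal scales, by contrast, the analogy with Hilbert spaces persists. We prove that Lipschitz maps from a doubling space with a Poincar\'e inequality to a $\Cat\kappa$ space are differentiable almost everywhere. Such a space must therefore be rectifiable if it has a bi-Lipschitz embedding in a $\Cat\kappa$ space.
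\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A geodesic space $(\Y,\sfd)$ is $\Cat\kappa$ when its triangles are no fatter than those with the same side lengths in the model surface $\M_\kappa$ of curvature $\kappa$; see \cite{BH99,Bac14}. For $\kappa=0$ this says that the midpoint $m$ of two points $x,y$ satisfies
\[
\sfd^2(z,m)\leq\tfrac12\sfd^2(z,x)+\tfrac12\sfd^2(z,y)-\tfrac14\sfd^2(x,y)\qquad\forall z\in\Y.
\]
In a Hilbert space this is an identity, and much of Hilbertian convex analysis carries over to complete $\Cat0$ spaces. Di Marino, Gigli, Pasqualetto and Soultanis \cite{DGPS} showed that the analogy is exact at the level of Sobolev calculus: if $\Y$ is locally $\Cat\kappa$, then $W^{1,2}(\Y,\sfd,\mu)$ is a Hilbert space for every boundedly finite Radon measure $\mu$. In this paper we test the analogy on two classical theorems, Mazur's and Rademacher's.

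\bigskip

Mazur's theorem states that in a Hilbert, or Banach, space the closed convex hull of a compact set is compact. In a $\Cat\kappa$ space the hull is built by joining points with geodesics infinitely many times, and it is much harder to control. The proof in \cite{DGPS} passes through such hulls, and uses the basic fact available about them \cite[Lemma 2.4]{DGPS}:
\begin{equation}\label{eq:sep}
\begin{array}{l}
\text{if a separable set lies in a closed ball of radius less than $D_\kappa/2$,}\\
\text{then its closed convex hull is separable and lies in the same ball.}
\end{array}
\end{equation}
Here $D_\kappa$ is the diameter of $\M_\kappa$. Gromov \cite[6.B$_1$(f)]{Gro93} asked whether Mazur's theorem holds in complete $\Cat0$ spaces. The question is also discussed in \cite{KR07,Bac23,LP22,BKS24}, and to our knowledge it has remained open, even for three points and even in finite dimension. The answer is negative.

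\begin{theorem}[Non-compact convex hulls]\label{main}
Let $\kappa\in\R$ and $0<R<D_\kappa/2$. There is a complete $\Cat\kappa$ space containing three points whose closed convex hull is not compact. The space is a countable union of sectors of $\M_\kappa$ of radius $R$ with a common vertex, and it is locally compact away from that vertex.
\end{theorem}

More is true: \eqref{eq:sep} is the only restriction on what the hull of a finite set may contain. Let $\tn(r)$ denote $\tan(\sqrt\kappa\,r)$, $r$ or $\tanh(\sqrt{-\kappa}\,r)$, according to whether $\kappa$ is positive, zero or negative.

\begin{theorem}[Universality of convex hulls]\label{main2}
There is an absolute constant $c>0$ with the following property. Let $\kappa\in\R$ and $0<\rho<R<D_\kappa/2$, and let $\Z$ be a separable $\Cat\kappa$ space all of whose points are within distance $\rho$ of some $o\in\Z$.

Then $\Z$ embeds isometrically in a complete $\Cat\kappa$ space $\Y=\bar B_R(o)$ which is the closed convex hull of finitely many points. If $\tn(\rho)\leq c\,\tn(R)$, three points suffice.
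\end{theorem}

Some comments on these statements:
\begin{itemize}
\item[i)] If $\kappa\geq0$, the last condition holds once $R$ is close enough to $D_\kappa/2$. So every bounded separable $\Cat0$ space is a convex subset of the closed convex hull of three points. Such a hull can contain a ball of $\ell^2$, and then it is neither finite-dimensional nor $\sigma$-compact. For $\kappa<0$ we obtain three generators only when $\rho$ is small.

\item[ii)] The closest earlier result is due to Basso, Krifon and Soultanis \cite{BKS24}. They found a finite set with non-compact hull in a space with a conical geodesic bicombing, which is a weaker form of non-positive curvature. Lytchak and Petrunin \cite{LP22} showed that hulls of three points are already complicated in generic Riemannian manifolds. Hulls in two-dimensional complexes were studied algorithmically in \cite{LMO20}.

\item[iii)] Two known ideas enter our construction. One is the use of thin triangles whose angles are square summable but not summable. It goes back to Monod's bounded $\Cat0$ space without extreme points \cite{Mon16}; see also \cite{LP23}. Those examples are modelled on trees. The other is the use of cones over graphs of large girth, as in Gromov \cite{Gro03} and Kondo \cite{Kon12}. The cycles of the graph are what allows finitely many points to generate an infinite configuration.

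\item[iv)] In a proper space Mazur's theorem is trivially true, but it has no uniform version, even among compact two-dimensional spaces; see Remark \ref{re:finite}. Our examples are singular, and we do not know whether a uniform version holds for Hadamard manifolds.
\end{itemize}

\bigskip

Here is the mechanism for $\kappa=0$. Let $G$ be a metric graph with no cycle shorter than $2\pi$, so that the cone over $G$ is $\Cat0$. If $v\in G$ is the midpoint of an arc of length $2\ell<\pi$ from $v'$ to $v''$, then $(r\cos\ell,v)$ is the midpoint of $(r,v')$ and $(r,v'')$. Thus a step of size $\ell$ in the graph costs only about $\ell^2$ in the radius. We build $G$ in finite layers $V_k$, each point of $V_{k+1}$ being joined to two points of $V_k$ by edges of length $\ell_k\approx k^{-2/3}$. The layers go to infinity, while the radius stays bounded away from zero. Short cycles can be avoided because the layers grow exponentially in $k$, whereas a short cycle has only $O(k^{2/3})$ edges. This is done in Sections \ref{se:graph} and \ref{se:conical}. In Section \ref{se:general} we prove Theorem \ref{main2} by gluing far apart rays of the cone to geodesics of $\Z$.

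\bigskip

We turn to Rademacher's theorem, which does survive. A \emph{PI space} is a complete metric space with a doubling measure and a Poincar\'e inequality. By Cheeger's theorem \cite{Che99}, such a space is covered by charts $(U,\varphi)$ in which real-valued Lipschitz functions are differentiable almost everywhere; see Section \ref{se:rad}. Cheeger and Kleiner \cite{CK09} extended this to maps into Hilbert spaces, and more generally into Banach spaces with the Radon--Nikod\'ym property. Below, $\T_y\Y$ is the tangent cone at $y$, with distance $\sfd_y$, and $\log_yp\in\T_y\Y$ is the initial velocity of the geodesic $[0,1]\to\Y$ from $y$ to $p$.

\begin{theorem}[Rademacher's theorem for $\Cat\kappa$ targets]\label{main3}
Let $(\X,\sfd_\X,\mm)$ be a PI space and $(U,\varphi)$ a chart, with $\varphi:\X\to\R^n$. Let $\Y$ be locally $\Cat\kappa$ and $f:\X\to\Y$ Lipschitz.

Then for $\mm$-a.e.\ $x\in U$ there are a subcone $E_x\subset\T_{f(x)}\Y$, isometric to a Euclidean space, and a linear map $\d_xf:\R^n\to E_x$ such that, as $y,z\to x$,
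\begin{align}
\sfd\big(f(y),f(z)\big)&=\big|\d_xf(\varphi(y)-\varphi(z))\big|+o\big(\sfd_\X(x,y)+\sfd_\X(x,z)\big),\label{eq:md}\\
\sfd_{f(x)}\big(\log_{f(x)}f(y)&,\,\d_xf(\varphi(y)-\varphi(x))\big)=o\big(\sfd_\X(x,y)\big).\label{eq:cd}
\end{align}
\end{theorem}

\begin{corollary}[Rectifiability]\label{cor:rect}
Suppose that a PI space $\X$ has a bi-Lipschitz embedding in a locally $\Cat\kappa$ space. Then $\mm$-almost all of $\X$ is covered by countably many Borel sets $A_j$ such that $A_j$ is bi-Lipschitz to a subset of some $\R^{n_j}$ and $\mm|_{A_j}\ll\mathcal H^{n_j}$. If $\X$ is itself locally $\Cat\kappa$, then $\T_x\X$ is a Euclidean space for $\mm$-a.e.\ $x$.
\end{corollary}

For Euclidean or rectifiable sources, results of this type are due to Kirchheim \cite{Kir94}, Lytchak \cite{Lyt04} and Gigli--Tyulenev \cite{GT21}. Pauls \cite{Pau01} proved that non-abelian Carnot groups do not embed in $\Cat0$ spaces. For general sources and arbitrary targets, Cheeger, Kleiner and Schioppa \cite{CKS16} constructed a seminorm that computes the speed of $f$ along curves, and derived non-embedding results from it. Such a seminorm need not compute distances: \eqref{eq:md} fails for the identity map of the Heisenberg group. Kapovitch and Ketterer \cite{KK20} obtained a Riemannian structure on $\Cat\kappa$ spaces satisfying a curvature-dimension condition. Corollary \ref{cor:rect} shows that, for Euclidean tangent cones almost everywhere, doubling and a Poincar\'e inequality are enough.

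Theorem \ref{main3} and Corollary \ref{cor:rect} are proved in Section \ref{se:rad} with the calculus of \cite{DGPS}. That section does not depend on Sections \ref{se:graph}--\ref{se:general}.

\section{$\Cat\kappa$-spaces, cones and tangent cones}

\subsection{Definition and basic properties}\label{se:cat}
Geodesics are minimizing and have constant speed. We have $D_\kappa=\pi/\sqrt\kappa$ if $\kappa>0$, and $D_\kappa=\infty$ otherwise.

\begin{definition}[$\Cat\kappa$ spaces]\label{def:cat}
A geodesic space $\Y$ is $\Cat\kappa$ if the following holds. Let $x,y,z\in\Y$ span a triangle of perimeter less than $2D_\kappa$, and let $m$ satisfy $\sfd(x,m)+\sfd(m,y)=\sfd(x,y)$. Then $\sfd(z,m)$ is at most the distance between the corresponding points of a triangle in $\M_\kappa$ with the same side lengths.

A metric space is locally $\Cat\kappa$ if each of its points has a $\Cat\kappa$ neighbourhood.
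\end{definition}

The comparison involves only the mutual distances of four points. A subset is \emph{convex} if it contains every geodesic between two of its points, and the \emph{closed convex hull} of a set is the smallest closed convex set containing it. We use the following standard facts.
\begin{itemize}
\item[a)] Points at distance less than $D_\kappa$ are joined by a unique geodesic, and balls of radius less than $D_\kappa/2$ are convex \cite[II.1.4]{BH99}. If the diameter is less than $D_\kappa/2$, comparison with $\M_\kappa$ shows that every function $\sfd(p,\cdot)$ is convex.
\item[b)] The completion of a $\Cat\kappa$ space is $\Cat\kappa$ \cite[II.3.11]{BH99}.
\item[c)] Gluing two $\Cat\kappa$ spaces along a compact geodesic segment, or at a point, gives a $\Cat\kappa$ space in which both embed isometrically. This is Reshetnyak's theorem \cite[II.11.1]{BH99}.
\end{itemize}
We apply b) and c) only when the resulting space has diameter less than $D_\kappa$.

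\subsection{Cones over graphs}\label{se:cones}
Our graphs are connected and have edges of positive length. They carry the induced length distance $\sfd_G$, and bounded sets meet only finitely many edges. An \emph{arc} is an embedded path, a \emph{cycle} is an embedded loop, and the \emph{girth} is the infimum of the lengths of cycles.

Suppose that $G$ has girth at least $2\pi$. Two distinct arcs with the same endpoints contain a cycle in their union, so
\begin{equation}\label{eq:arc}
\text{every arc of length at most $\pi$ is a geodesic.}
\end{equation}
Similarly, triangles of perimeter less than $2\pi$ are tripods, so $G$ is $\Cat1$.

Fix $\kappa$ and $0<R<D_\kappa/2$. The \emph{cone} $C(G)$ is $[0,R]\times G$ with $\{0\}\times G$ collapsed to a point $o$. The distance between $(r,v)$ and $(r',v')$ is the third side of the triangle in $\M_\kappa$ with sides $r,r'$ and included angle $\min\{\sfd_G(v,v'),\pi\}$. In particular,
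\begin{equation}\label{eq:far}
\sfd\big((r,v),(r',v')\big)=r+r'\qquad\text{if }\sfd_G(v,v')\geq\pi.
\end{equation}
The cone is complete \cite[I.5.9]{BH99}. By Berestovskii's theorem \cite[II.3.14]{BH99} and the convexity of balls, it is $\Cat\kappa$ when $G$ has girth at least $2\pi$.

A \emph{sector} is the part of $C(G)$ lying over an arc of length at most $\pi$. By \eqref{eq:arc}, it is isometric to a convex circular sector of $\M_\kappa$. We shall need one formula from trigonometry. If an isosceles triangle in $\M_\kappa$ has legs of length $r\leq R$ and apex angle $2\ell<\pi$, then the distance $r'$ from the apex to the base satisfies
\begin{equation}\label{eq:trig}
\tn(r')=\tn(r)\cos\ell.
\end{equation}

\subsection{The tangent cone and its linear vectors}\label{se:tangent}
This subsection is used only in Section \ref{se:rad}. Let $\Y$ be a $\Cat\kappa$ space of diameter less than $D_\kappa/2$. The tangent cone $\T_y\Y$ is the Euclidean cone over the completed space of directions at $y$. It is a complete $\Cat0$ space. For $w,\xi\in\T_y\Y$ one sets
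\[
|w|:=\sfd_y(0,w),\qquad\la w,\xi\ra:=\tfrac12\big(|w|^2+|\xi|^2-\sfd_y^2(w,\xi)\big).
\]
The product is positively homogeneous in each variable. If $|\xi|=1$, then
\[
-\la w,\xi\ra=\lim_{t\to\infty}\big(\sfd_y(w,t\xi)-t\big),
\]
so $-\la\cdot,\xi\ra$ is the Busemann function of the ray through $\xi$. Hence, for all $w,w',\xi$,
\begin{equation}\label{eq:lipprod}
|\la w,\xi\ra-\la w',\xi\ra|\leq|\xi|\,\sfd_y(w,w').
\end{equation}

Put $F_p:=\frac12\sfd^2(p,\cdot)$. The following facts are taken from \cite[Theorem 2.9, Propositions 2.13, 2.17 and 2.20]{DGPS}.

\begin{proposition}[First order calculus]\label{prop:calc}
\
\begin{itemize}
\item[i)] If $\mathcal D\subset\Y$ is dense, the vectors $\lambda\log_yp$ with $\lambda\in\Q^+$ and $p\in\mathcal D$ are dense in $\T_y\Y$.
\item[ii)] The right derivative at $0$ of $F_p$ along the geodesic $[0,1]\to\Y$ from $y$ to $z$ is $-\la\log_yz,\log_yp\ra$.
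\item[iii)] Let $\sigma$ be a Lipschitz curve in $\Y$. For a.e.\ $t$ there are $\dot\sigma^+_t,\dot\sigma_t^-\in\T_{\sigma_t}\Y$ such that
\[
\lim_{s\downarrow0}\frac{F_p(\sigma_{t\pm s})-F_p(\sigma_t)}{s}=-\la\dot\sigma_t^\pm,\log_{\sigma_t}p\ra\qquad\forall p\in\Y.
\]
\end{itemize}
\end{proposition}

Since $F_p$ is convex, ii) gives
\begin{equation}\label{eq:conv}
\la\log_yz,\log_yp\ra\geq F_p(y)-F_p(z).
\end{equation}
It also shows that $y\mapsto\la\log_yz,\log_yp\ra$ is Borel, being a pointwise limit of continuous functions.

In a complete $\Cat0$ cone $T$, call $w$ \emph{linear} if there is $w^-\in T$ with $\la w,\xi\ra+\la w^-,\xi\ra=0$ for every $\xi\in T$.

\begin{lemma}[Linear vectors]\label{le:lin}
Any finitely many linear vectors of $T$ lie in a subcone $E$ which is isometric to a Euclidean space and on which $\la\cdot,\xi\ra$ is linear for every $\xi\in T$.
\end{lemma}
\begin{proof}
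We argue by induction on the number of vectors. If they all vanish, take $E=\{0\}$. Otherwise let $w$ be a non-zero one, rescaled so that $|w|=1$. The choices $\xi=w$ and $\xi=w^-$ give $|w^-|=1$ and $\la w,w^-\ra=-1$. So the rays through $w$ and $w^-$ form a line, and their Busemann functions $b^\pm$ satisfy $b^++b^-=0$ on all of $T$.

From any point of $T$ issue two rays asymptotic to the two ends of this line. Along their union the $1$-Lipschitz function $b^-=-b^+$ has slope one, so the union is a line parallel to the given one. By the product decomposition theorem \cite[II.2.14]{BH99}, we have $T=\R\times T'$, where $T'=\{b^+=0\}$ is a closed convex subcone and $w=(1,0)$.

In this decomposition $\la(t,\xi),(t',\xi')\ra=tt'+\la\xi,\xi'\ra$. Hence the $T'$-components of the remaining vectors are linear in $T'$. The inductive hypothesis provides $E'\subset T'$, and we take $E:=\R\times E'$.
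\end{proof}

\section{A graph generated by three points}\label{se:graph}

Step 1 below resembles the free completion of a partial projective plane. Step 2 is a greedy construction of the kind commonly used for graphs of large girth, see \cite{ES63}.

\begin{proposition}[The graph]\label{prop:graph}
For every $\eps\in(0,1)$ there are a graph $G$ of girth at least $2\pi$, a cycle $V_0\subset G$ of length $5\pi/2$, non-empty finite sets $V_1,V_2,\ldots\subset G$ and numbers $\ell_0,\ell_1,\ldots\in(0,\pi/2)$ such that:
\begin{itemize}
\item[i)] for $k\geq0$, each point of $V_{k+1}$ is the midpoint of an arc of length $2\ell_k$ with endpoints in $V_k$;
\item[ii)] $\prod_{k\geq2}\cos\ell_k\geq1-\eps$;
\item[iii)] the distance from $V_k$ to $V_0$ tends to infinity with $k$.
\end{itemize}
\end{proposition}

\begin{proof}
For $k\geq2$ let $\ell_k:=ak^{-2/3}$. Since $\sum k^{-4/3}<\infty$, we can fix $a\in(0,1)$ so small that ii) holds. Since $1/\ell_k=o(k)$, we can then fix an integer $N\geq2$ with
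\begin{equation}\label{eq:N}
2^{k-3}N\geq10^{1+2\pi/\ell_k}\qquad\forall k\geq2.
\end{equation}

\noindent\textsc{Step 1: many distant points.}
Put
\[
s:=\frac{5\pi}{8N},\qquad\lambda:=\pi-\frac s2,\qquad\ell_0:=\ell_1:=\frac\lambda2,
\]
so that $3\pi/4<\lambda<\pi$ and $2\lambda+s=2\pi$. Let $V_0$ be a circle of length $5\pi/2$, and mark on it $4N$ points with spacing $s$. Join each of the $2N$ antipodal pairs of marked points by a new edge of length $\lambda$.

A cycle containing exactly one new edge has length at least $\lambda+5\pi/4>2\pi$. The new edges have distinct endpoints, so a cycle containing two or more of them has length at least $2\lambda+2s>2\pi$. Let $V_1$ be the set of the midpoints of the new edges. Its $2N$ points are at mutual distance at least $\lambda+s$.

Now divide $V_1$ into $N$ pairs and join each pair by a further edge of length $\lambda$. Call the resulting graph $G_2$, and let $V_2$ be the set of the midpoints of these $N$ edges. A cycle through one of these edges also contains a path of the previous graph between two distinct points of $V_1$. Its length is therefore at least $2\lambda+s=2\pi$, and $G_2$ has girth at least $2\pi$. For the same reason,
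\begin{equation}\label{eq:V2}
\text{distinct points of $V_2$ are at distance at least $\tfrac\lambda2+(\lambda+s)+\tfrac\lambda2=2\pi$ in $G_2$.}
\end{equation}

\noindent\textsc{Step 2: the layers.}
We add sets $V_3,V_4,\ldots$ of new vertices, with $\#V_k=2^{k-2}N$. Each vertex of $V_{k+1}$ will be joined by edges of length $\ell_k$ to two distinct vertices of $V_k$, its \emph{parents}. No vertex will have more than $8$ children. We call these edges \emph{layer edges}; each vertex meets at most $10$ of them.

Let $k\geq2$. Suppose that $V_k$ is complete, that fewer than $2\,\#V_k$ vertices of $V_{k+1}$ have been added, and that the current graph has girth at least $2\pi$. Call a vertex of $V_k$ \emph{free} if it has fewer than $8$ children. There are fewer than $4\,\#V_k$ edges between $V_k$ and $V_{k+1}$, so more than half of the vertices of $V_k$ are free. Fix a free vertex $x$.

Consider a vertex $y\in V_k$ at distance less than $2\pi$ from $x$. A shortest path from $x$ to $y$ contains no edge of $G_2$. Indeed, a maximal non-trivial subpath in $G_2$ would join two distinct points of $V_2$, contrary to \eqref{eq:V2}. So the path consists of layer edges. These have length at least $\ell_k$, and there are at most $2\pi/\ell_k$ of them. By \eqref{eq:N}, the number of such vertices $y$, including $x$, is at most
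\[
10^{1+2\pi/\ell_k}\leq\tfrac12\#V_k.
\]
Hence some free vertex $y$ is at distance at least $2\pi$ from $x$. Add a new vertex with parents $x$ and $y$. Every cycle created in this way contains a path from $x$ to $y$ in the previous graph, so the girth is still at least $2\pi$.

Continuing in this way we complete all the layers. Let $G$ be the union of the graphs obtained. For $k\geq2$, the distance from a point of $V_k$ to $G_2$ is $\sum_{j=2}^{k-1}\ell_j$, which tends to infinity. This proves iii), and it shows that bounded sets meet finitely many edges. Each cycle of $G$ appears at a finite stage, so $G$ has girth at least $2\pi$. Property i) holds by construction.
\end{proof}

\section{Proof of the main result in the conical case}\label{se:conical}

Fix $\kappa$ and $R$. Let $G$ be given by Proposition \ref{prop:graph}, and let $a_1,a_2,a_3$ divide the cycle $V_0$ into three arcs of length $5\pi/6$. Put
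\[
c_G:=\cos\frac{5\pi}{12}\,\prod_{k\geq0}\cos\ell_k\in(0,1).
\]
We estimate convex hulls in a form that can be used again in the next section.

\begin{proposition}[Propagation along the layers]\label{prop:hull}
Let $\Y$ be a $\Cat\kappa$ space and $q:C(G)\to\Y$ a map which is isometric on every sector. Let $H\subset\Y$ be closed and convex, and let $v\in V_k$ with $k\geq2$.
\begin{itemize}
\item[i)] If $H$ contains $q(o)$ and $q(R,u)$ for all $u\in V_2$, then $q(r,v)\in H$ whenever $\tn(r)\leq(1-\eps)\tn(R)$.
\item[ii)] If $H$ contains $q(R,a_j)$ for $j=1,2,3$, then $q(r,v)\in H$ whenever $\tn(r)\leq c_G\,\tn(R)$.
\end{itemize}
\end{proposition}

\begin{proof}
The set $H':=q^{-1}(H)$ meets every sector in a closed convex set.

We first check that $o\in H'$ in case ii) too. The set $H'$ contains the chords joining the points $(R,a_j)$ in the three sectors over $V_0$, so it contains a point over each $u\in V_0$. Take two such points over the ends of an arc of $V_0$ of length $\pi$. The sector over this arc is a half-disc, and the segment between the two points passes through $o$.

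In both cases we may therefore define
\[
\tau(u):=\max\{\tn(r)\,:\,(r,u)\in H'\},\qquad u\in G,
\]
and $(r,u)\in H'$ holds if and only if $\tn(r)\leq\tau(u)$. Let $u$ lie on an arc of length $2\ell<\pi$ with endpoints $u',u''$, and choose $r$ with $\tn(r)=\min\{\tau(u'),\tau(u'')\}$. Then $H'$ contains the solid triangle with vertices $o$, $(r,u')$ and $(r,u'')$. By \eqref{eq:trig},
\begin{equation}\label{eq:tau}
\tau(u)\geq\min\{\tau(u'),\tau(u'')\}\cos\ell.
\end{equation}
Together with Proposition \ref{prop:graph} i), this gives
\[
\inf_{V_{j+1}}\tau\geq\cos\ell_j\,\inf_{V_j}\tau\qquad\forall j\geq0.
\]
In case i) we start the iteration from $\tau=\tn(R)$ on $V_2$. In case ii) we start it from the bound $\tau\geq\cos(5\pi/12)\,\tn(R)$ on $V_0$, which follows from \eqref{eq:tau}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The space $\Y:=C(G)$ is complete and $\Cat\kappa$. It is a countable union of sectors and is locally compact away from $o$. Let $H$ be the closed convex hull of the three points $(R,a_j)$, and define $r>0$ by $\tn(r)=c_G\,\tn(R)$.

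By Proposition \ref{prop:graph} iii), there is a sequence $(v_i)$ in $\bigcup_{k\geq2}V_k$ with mutual distances at least $\pi$. Proposition \ref{prop:hull} ii), applied to the identity map, gives $(r,v_i)\in H$ for all $i$. By \eqref{eq:far} these points are at mutual distance $2r$, so $H$ is not compact.
\end{proof}

\begin{remark}\label{re:finite}{\rm
Take $\kappa=0$ and $R=1$, and stop the construction of $G$ after finitely many layers. The same proof gives, for every $m$, a compact two-dimensional $\Cat0$ space of diameter $2$ in which the hull of three points contains $m$ points at mutual distance $2c_G$. The constant $c_G$ does not depend on $m$.
\fr}\end{remark}

\section{The general case}\label{se:general}

Let $\Z,o,\rho,R$ be as in Theorem \ref{main2}. Let $G$ be given by Proposition \ref{prop:graph}, for a value of $\eps$ to be chosen later. Fix a dense sequence $(z_i)$ in $\Z$, and points $v_i\in\bigcup_{k\geq2}V_k$ with
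\[
\sfd_G(v_i,v_j)>10\pi\qquad\text{for }i\neq j.
\]
Put $r_i:=\sfd(o,z_i)\leq\rho$, and let $\sigma_i:[0,r_i]\to\Z$ be the unit speed geodesic from $o$ to $z_i$.

Define $\Y_0$ as the quotient of the set $\Z\sqcup C(G)$ by the identifications
\begin{equation}\label{eq:glue}
(r,v_i)\sim\sigma_i(r),\qquad 0\leq r\leq r_i,\quad i\in\N.
\end{equation}
In particular, the vertex of the cone is identified with $o\in\Z$. Let $q:C(G)\to\Y_0$ be the projection. A \emph{chain} is a path in $\Y_0$ made of finitely many geodesics of $\Z$ and of $C(G)$. Let $\sfd_0(x,y)$ be the infimum of the lengths of the chains from $x$ to $y$.

The set along which we glue is in general not convex in $\Z$, so Reshetnyak's theorem does not apply to $\Y_0$. We shall instead lift any four points of $\Y_0$ to a space to which it does apply.

\begin{proposition}[Gluing along distant rays]\label{prop:glue}
$(\Y_0,\sfd_0)$ is a $\Cat\kappa$ space, and all its points are within distance $R$ of $o$. The inclusion of $\Z$ is isometric, and $q$ is isometric on every sector.
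\end{proposition}

\begin{proof}
\textsc{Step 1: an auxiliary space.}
Let $G_i$ be the closed ball of radius $5\pi$ about $v_i$, with its own length distance. The $G_i$ are disjoint graphs of girth at least $2\pi$. Let $P$ be obtained by gluing each $C(G_i)$ to $\Z$ along the single segment given by \eqref{eq:glue}. By Reshetnyak's theorem, $P$ is an increasing union of $\Cat\kappa$ spaces, each isometrically embedded in the next. Hence $P$ is $\Cat\kappa$, and it contains $\Z$ and every $C(G_i)$ isometrically. As a set, $P$ is a subset of $\Y_0$.

Let $W$ be obtained by gluing $P$ and a separate copy of $C(G)$ at the point $o$ only. Then $W$ is $\Cat\kappa$, and the natural map $W\to\Y_0$ is $1$-Lipschitz.

\smallskip
\noindent\textsc{Step 2: short chains.}
Put $|x|:=\sfd(o,x)$ for $x\in\Z$, and $|x|:=r$ for $x=q(r,v)$. For $x\neq o$ define
\[
\theta(x):=0\quad\text{if }x\in\Z,\qquad\qquad\theta(x):=\min_i\sfd_G(v,v_i)\quad\text{if }x=q(r,v).
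\]
These definitions are compatible with \eqref{eq:glue}. The map $x\mapsto(|x|,\theta(x))$ takes values in the cone over the half-line $[0,\infty)$, with $o$ sent to the vertex. It is $1$-Lipschitz on $\Z$ and on $C(G)$, hence on $\Y_0$. It follows that $\sfd_0(o,x)=|x|\leq R$ and, by \eqref{eq:far}, that
\begin{equation}\label{eq:far2}
\sfd_0(x,y)=|x|+|y|\qquad\text{if }|\theta(x)-\theta(y)|\geq\pi.
\end{equation}

Say that $x,y$ are \emph{close} if $\sfd_0(x,y)<|x|+|y|$. Consider a chain from $x$ to $y$ of length less than $|x|+|y|$. It does not pass through $o$. Moreover, any two of its points $x',y'$ satisfy $|\theta(x')-\theta(y')|<\pi$. Otherwise, if $x'$ precedes $y'$, \eqref{eq:far2} would bound its length from below by
\[
\sfd_0(x,x')+|x'|+|y'|+\sfd_0(y',y)\geq|x|+|y|.
\]
If $\theta(x)\leq4\pi$, the chain thus stays in $\{\theta<5\pi\}$. Each of its pieces in $C(G)$ then lies in a single $C(G_i)$, so the chain is a path of the same length in $P$. If $\theta(x)\geq\pi$, the chain stays in $\{\theta>0\}$, where no identification is made, so it is a path of the same length in $C(G)$. Taking the infimum over chains, we obtain for close points $x,y$ that $|\theta(x)-\theta(y)|<\pi$ and
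\begin{equation}\label{eq:cases}
\sfd_0(x,y)=\sfd_P(x,y)\quad\text{if }\theta(x)\leq4\pi,\qquad\quad\sfd_0(x,y)=\sfd_{C(G)}(x,y)\quad\text{if }\theta(x)\geq\pi.
\end{equation}

\noindent\textsc{Step 3: lifting four points.}
Let $A\subset\Y_0$ have at most four points. We lift it to $W$ as follows. If $o\in A$, we lift it to $o$; it is close to no point. We divide the other points into classes, by the equivalence relation that closeness generates on $A$. On each class $\theta$ varies by less than $3\pi$. If a class contains a point with $\theta<\pi$, then $\theta<4\pi$ on the whole class, and we lift the class to $P$. Otherwise $\theta\geq\pi$ on the class, and we lift it to the copy of $C(G)$.

This lift $x\mapsto\tilde x$ preserves distances. For close pairs this is \eqref{eq:cases}. For the other pairs,
\[
\sfd_0(x,y)\leq\sfd_W(\tilde x,\tilde y)\leq|x|+|y|=\sfd_0(x,y).
\]

Applied to two points, this shows that $\sfd_0$ is a distance. It also shows that $\Y_0$ is geodesic, since a geodesic of $W$ between the lifts projects to a geodesic. Applied to four points, it shows that $\Y_0$ inherits from $W$ the comparison of Definition \ref{def:cat}. Points of $\Z$ are lifted to $\Z\subset P$, so the inclusion of $\Z$ is isometric.

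\smallskip
\noindent\textsc{Step 4: sectors.}
Let $\bar x=(r,u)$ and $\bar y=(r',u')$, with $\sfd_G(u,u')\leq\pi$, and put $x:=q(\bar x)$, $y:=q(\bar y)$. We have
\[
\sfd_0(x,y)\leq\sfd_{C(G)}(\bar x,\bar y)\leq r+r',
\]
and we must show that the first inequality is an equality. This is clear if $x,y$ are not close. If they are close and $\theta(x)\geq\pi$, it follows from \eqref{eq:cases}. In the remaining case $\theta(x)<\pi$, so $u$ and $u'$ lie in the same $G_i$. Then \eqref{eq:cases} gives
\[
\sfd_0(x,y)=\sfd_P(x,y)=\sfd_{C(G_i)}(\bar x,\bar y)\geq\sfd_{C(G)}(\bar x,\bar y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Choose $\eps$ so that $\tn(\rho)\leq(1-\eps)\tn(R)$. In the completion of $\Y_0$, let $\Y$ be the closed convex hull of the finite set $\{o\}\cup\{q(R,u):u\in V_2\}$. It is a complete $\Cat\kappa$ space, and all its points are within distance $R$ of $o$. By Proposition \ref{prop:glue} we can apply Proposition \ref{prop:hull} i), which gives
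\[
z_i=q(r_i,v_i)\in\Y\qquad\forall i\in\N.
\]
Since $\Y$ is closed, it contains $\Z$.

For the last claim, fix once and for all a graph $G$ corresponding to $\eps=1/2$, and put $c:=c_G$. If $\tn(\rho)\leq c\,\tn(R)$, let $\Y$ be the closed convex hull of the three points $q(R,a_j)$, and use Proposition \ref{prop:hull} ii) in the same way.
\end{proof}

\section{Differentiability of Lipschitz maps}\label{se:rad}

\subsection{PI spaces}
A Borel function $G\geq0$ is an \emph{upper gradient} of $g:\X\to\R$ if $|g(\gamma_1)-g(\gamma_0)|\leq\int_\gamma G\,\d s$ for every rectifiable curve $\gamma:[0,1]\to\X$. For locally Lipschitz $g$, the slope
\[
\lip\,g(x):=\varlimsup_{y\to x}\frac{|g(y)-g(x)|}{\sfd_\X(x,y)}
\]
is an upper gradient. We call $(\X,\sfd_\X,\mm)$ a \emph{PI space} if it is complete, $\mm$ is doubling, and there are $C,\Lambda\geq1$ and $s\in(1,\infty)$ such that
\begin{equation}\label{eq:PI}
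\frac1{\mm(B)}\int_B|g-g_B|\,\d\mm\leq Cr\Big(\frac1{\mm(\Lambda B)}\int_{\Lambda B}G^s\,\d\mm\Big)^{1/s}
\end{equation}
for every ball $B$ of radius $r$, every locally integrable $g$ and every upper gradient $G$ of $g$. Here $g_B$ is the mean of $g$ on $B$.

\begin{theorem}[Cheeger {\cite[Theorems 4.38 and 6.1]{Che99}}]\label{thm:cheeger}
Let $\X$ be a PI space.
\begin{itemize}
\item[i)] Almost all of $\X$ is covered by countably many \emph{charts} $(U,\varphi)$. This means that $U$ is Borel, $\varphi:\X\to\R^n$ is Lipschitz, and for every locally Lipschitz $g$ and a.e.\ $x\in U$ there is a unique $\d_xg\in(\R^n)^*$, depending measurably on $x$, such that
\[
g(y)-g(x)=\d_xg(\varphi(y)-\varphi(x))+o(\sfd_\X(x,y)).
\]
\item[ii)] If $G$ is a bounded upper gradient of a Lipschitz function $g$, then $\lip\,g\leq G$ almost everywhere.
\end{itemize}
\end{theorem}

The uniqueness in i) means that, for a.e.\ $x\in U$,
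\begin{equation}\label{eq:indep}
\lip(\alpha\circ\varphi)(x)>0\qquad\forall\alpha\in(\R^n)^*\setminus\{0\}.
\end{equation}

Now let $f$ be as in Theorem \ref{main3}. The space $\X$ is covered by countably many open balls $B$, each of which is mapped into a closed $\Cat\kappa$ ball of radius less than $D_\kappa/4$. So we may assume that $U$ is contained in one such $B$. Let $\Y'$ be the closed convex hull of $f(B)$ in the corresponding ball of $\Y$. It has diameter less than $D_\kappa/2$ and is separable by \eqref{eq:sep}. Its tangent cones are subcones of those of $\Y$, and from now on we work with them.

Fix a countable dense set $\X_0\subset B$ and a countable dense set $\mathcal D\subset\Y'$ containing $f(\X_0)$. After removing a null set from $U$, we may assume that the covectors
\[
\omega_p(x):=-\d_x(F_p\circ f),\qquad p\in\mathcal D,
\]
exist at every $x\in U$ and are Borel in $x$.

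\subsection{Construction of the differential}
The following argument combines the one-sided derivatives of \cite{DGPS} with an idea from \cite{CK09}: by Theorem \ref{thm:cheeger} ii), velocities of curves span the tangent space.

\begin{proposition}[Weak differential]\label{prop:weak}
For a.e.\ $x\in U$ there are a Euclidean subcone $E_x\subset\T_{f(x)}\Y'$ and a linear map $\d_xf:\R^n\to E_x$ such that
\begin{equation}\label{eq:weak}
\omega_p(x)(v)=\la\d_xf(v),\log_{f(x)}p\ra\qquad\forall v\in\R^n,\ p\in\mathcal D.
\end{equation}
For each $v$, the function $x\mapsto|\d_xf(v)|$ is measurable.
\end{proposition}

\begin{proof}
For $x\in U$, let $L_x$ be the set of those $v\in\R^n$ for which there are $w^+,w^-\in\T_{f(x)}\Y'$ with
\[
\la w^\pm,\log_{f(x)}p\ra=\pm\,\omega_p(x)(v)\qquad\forall p\in\mathcal D.
\]
By Proposition \ref{prop:calc} i), such a $w^+$ is linear. Choose a basis of the span of $L_x$ among the elements of $L_x$, and apply Lemma \ref{le:lin} to the corresponding vectors $w^+$. Extending by linearity, we see that $L_x$ is a vector space and that there is a linear map from $L_x$ to a Euclidean subcone satisfying \eqref{eq:weak}. We must prove that $L_x=\R^n$ almost everywhere.

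The vectors $w^\pm$ can be encoded by sequences $(\lambda_k,p_k)$ in $\Q^+\times\mathcal D$ for which $\lambda_k\log_{f(x)}p_k$ is Cauchy. The conditions involved are Borel in $x$, $v$ and the sequences, so $\{(x,v):v\in L_x\}$ is an analytic set. Hence, for $\alpha\in(\R^n)^*$, the function
\[
G_\alpha(x):=\sup\big\{|\alpha(v)|\,:\,v\in L_x,\ |v|\leq\Lip(\varphi)\big\}
\]
is $\mm$-measurable on $U$. Extend it by the constant $|\alpha|\,\Lip(\varphi)$ outside $U$.

Let $\gamma$ be a $1$-Lipschitz curve in $\X$. For a.e.\ $t$ with $\gamma_t\in U$, the derivative $v:=(\varphi\circ\gamma)'_t$ exists and Proposition \ref{prop:calc} iii) applies to $\sigma:=f\circ\gamma$ at $t$. At such a $t$ the function $F_p\circ\sigma$ has derivative $-\omega_p(\gamma_t)(v)$ for every $p\in\mathcal D$. Thus $v\in L_{\gamma_t}$, with $w^\pm=\dot\sigma^\pm_t$.

It follows that every Borel majorant of $G_\alpha$ is an upper gradient of $\alpha\circ\varphi$. Theorem \ref{thm:cheeger} ii) then gives $\lip(\alpha\circ\varphi)(x)\leq G_\alpha(x)$ for a.e.\ $x\in U$. Both sides are continuous in $\alpha$, so the null set can be taken independent of $\alpha$. By \eqref{eq:indep}, no non-zero $\alpha$ vanishes on $L_x$, that is, $L_x=\R^n$.

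Finally, by \eqref{eq:weak} and Proposition \ref{prop:calc} i),
\[
|\d_xf(v)|^2=\sup_{\lambda\in\Q^+,\,p\in\mathcal D}\big(2\lambda\,\omega_p(x)(v)-\lambda^2\sfd^2(f(x),p)\big),
\]
which is measurable in $x$.
\end{proof}

\subsection{Proof of Theorem \ref{main3} and Corollary \ref{cor:rect}}

\begin{proof}[Proof of Theorem \ref{main3}]
Remove from $U$ the null set on which Proposition \ref{prop:weak} fails, and let $e_1,\ldots,e_n$ be the standard basis of $\R^n$. Since $\mm$ is doubling, a.e.\ $x\in U$ is a density point of $U$ at which all the functions $\omega_p$ and $y\mapsto|\d_yf(e_j)|$ are approximately continuous. Fix such an $x$ and $\eps\in(0,1)$. The constants $C$ below may depend on $x$, but not on $\eps$, $r$, $y$ or $z$.

\smallskip
\noindent\textsc{Step 1: nearby differentials point towards the same points.}
For each of the $2n$ vectors $v=\pm e_j$, choose $\lambda_v\in\Q^+$ and $p_v\in\mathcal D$ such that the inequality
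\begin{equation}\label{eq:good}
\sfd_{f(y)}\big(\d_yf(v),\lambda_v\log_{f(y)}p_v\big)<\eps
\end{equation}
holds at $y=x$. By \eqref{eq:weak}, the square of the left hand side is
\[
|\d_yf(v)|^2+\lambda_v^2\,\sfd^2(f(y),p_v)-2\lambda_v\,\omega_{p_v}(y)(v),
\]
which is approximately continuous at $x$. So the set $A$ of those $y\in U$ which satisfy all the inequalities \eqref{eq:good} has density one at $x$.

\smallskip
\noindent\textsc{Step 2: a function with small slope.}
Let $r$ be small, $z\in\X_0\cap B_r(x)$ and $y\in A\cap B_{2\Lambda r}(x)$. Put $w:=\d_xf(\varphi(z)-\varphi(y))$. For $v=\pm e_j$, using \eqref{eq:lipprod} together with \eqref{eq:good} in the second and in the last line, we have
\begin{align*}
\omega_{f(z)}(y)(v)&=\la\d_yf(v),\log_{f(y)}f(z)\ra&&\text{by \eqref{eq:weak}}\\
&\geq\lambda_v\la\log_{f(y)}p_v,\log_{f(y)}f(z)\ra-C\eps r\\
&\geq\lambda_v\big(F_{p_v}(f(y))-F_{p_v}(f(z))\big)-C\eps r&&\text{by \eqref{eq:conv}}\\
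&=\lambda_v\,\omega_{p_v}(x)(\varphi(z)-\varphi(y))-C\eps r+o(r)&&\text{by definition of $\omega_{p_v}$}\\
&=\la w,\lambda_v\log_{f(x)}p_v\ra-C\eps r+o(r)&&\text{by \eqref{eq:weak}}\\
&\geq\la w,\d_xf(v)\ra-C\eps r+o(r).
\end{align*}
The error $o(r)$ is uniform in $y$ and $z$. Now consider the function
\[
g_z:=\tfrac12\sfd^2\big(f(z),f(\cdot)\big)-\tfrac12\big|\d_xf(\varphi(z)-\varphi(\cdot))\big|^2.
\]
Its differential at $y$ is the linear map $v\mapsto\la w,\d_xf(v)\ra-\omega_{f(z)}(y)(v)$. For $r$ small, we have just bounded it from above by $C\eps r$ on both $e_j$ and $-e_j$. Therefore
\[
\lip\,g_z\leq C\eps r\qquad\text{on }A\cap B_{2\Lambda r}(x).
\]

\noindent\textsc{Step 3: proof of \eqref{eq:md}.}
The function $g_z$ is $Cr$-Lipschitz on $B_{2\Lambda r}(x)$, and $A$ has density one at $x$. So \eqref{eq:PI} gives, for all small $r$ and all $z\in\X_0\cap B_r(x)$,
\[
\int_{B_{2r}(x)}|g_z-m_z|\,\d\mm\leq C\eps r^2\,\mm(B_{2r}(x)),
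\]
where $m_z$ is the mean of $g_z$ on $B_{2r}(x)$. By doubling there is $Q>0$ such that $\mm(B_{2r}(x))\leq C\delta^{-Q}\mm(B_{\delta r}(y))$ for all $y\in B_r(x)$ and $\delta\in(0,1)$. Comparing $g_z(y)$ with the mean of $g_z$ on $B_{\delta r}(y)$, we obtain
\[
\sup_{B_r(x)}|g_z-m_z|\leq C(\delta+\eps\delta^{-Q})\,r^2.
\]
Choose $\delta:=\eps^{1/(Q+1)}$. Since $g_z(z)=0$, it follows that
\[
\Big|\sfd^2\big(f(y),f(z)\big)-\big|\d_xf(\varphi(y)-\varphi(z))\big|^2\Big|\leq C\eps^{1/(Q+1)}r^2
\]
for $y\in B_r(x)$ and $z\in\X_0\cap B_r(x)$. By continuity this holds for all $z\in B_r(x)$. As $\eps$ is arbitrary and $|a-b|^2\leq|a^2-b^2|$ for $a,b\geq0$, we get \eqref{eq:md}.

\smallskip
\noindent\textsc{Step 4: proof of \eqref{eq:cd}.}
Now put $r:=\sfd_\X(x,y)$, $\xi:=\log_{f(x)}f(y)$ and $w:=\d_xf(\varphi(y)-\varphi(x))$. By \eqref{eq:md} we have $|\xi|=|w|+o(r)$, which settles the case $w=0$.

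The unit sphere of $E_x$ is compact, so it lies within distance $\eps$ of a finite set of vectors of the form $\eta=\lambda\log_{f(x)}p$, with $p\in\mathcal D$. For each of them, \eqref{eq:conv} and \eqref{eq:weak} give
\[
\la\xi,\eta\ra\geq\lambda\big(F_p(f(x))-F_p(f(y))\big)=\la w,\eta\ra+o(r).
\]
Take $\eta$ within distance $\eps$ of $w/|w|$. By \eqref{eq:lipprod} we get $\la\xi,w\ra\geq|w|^2-C\eps r^2+o(r^2)$, and so
\[
\sfd_{f(x)}^2(\xi,w)=|\xi|^2+|w|^2-2\la\xi,w\ra\leq C\eps r^2+o(r^2).
\]
This proves \eqref{eq:cd}, because $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rect}]
Let $f$ be the embedding and $(U,\varphi)$ a chart. Take $z=x$ in \eqref{eq:md}. Since $f$ is bi-Lipschitz, a.e.\ $x\in U$ belongs for some $k\in\N$ to the set
\[
U_k:=\big\{x\in U\,:\,\sfd_\X(x,y)\leq k\,|\varphi(x)-\varphi(y)|\ \text{ for all }y\in B_{1/k}(x)\big\},
\]
which is closed in $U$. Split each $U_k$ into countably many Borel sets of diameter less than $1/k$. On each of them $\varphi$ is bi-Lipschitz. By the theorem of De Philippis, Marchese and Rindler \cite{DMR17}, the measure $\varphi_*(\mm|_U)$ is absolutely continuous with respect to Lebesgue measure. Hence $\mm\ll\mathcal H^n$ on each of these sets.

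If $\X$ is locally $\Cat\kappa$, apply Theorem \ref{main3} to the identity map. Let $x$ satisfy \eqref{eq:cd}, and let $\gamma$ be a geodesic starting at $x$. Its initial velocity equals $t^{-1}\log_x\gamma_t$ for all small $t>0$, so by \eqref{eq:cd} it belongs to the closed cone $E_x$. These velocities are dense in $\T_x\X$, whence $\T_x\X=E_x$.
\end{proof}

\end{document}
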